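\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}
\nc{\BC}{\mathbb C}\nc{\BR}{\mathbb R}\nc{\BD}{\mathbb D}\nc{\BG}{\mathbb G}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}
\nc{\CK}{\mathcal K}\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}
\nc{\CQ}{\mathcal Q}\nc{\CR}{\mathcal R}\nc{\CV}{\mathcal V}
\nc{\bC}{\mathbf C}\nc{\bF}{\mathbf F}\nc{\sA}{\mathsf A}\nc{\fg}{\mathfrak g}
\nc{\gmod}{\fg\text{-}\mathrm{mod}}
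\nc{\Dmod}{\text{D-}\mathrm{mod}}
\nc{\PsId}{\mathrm{Ps}\text{-}\mathrm{Id}}
\nc{\Shv}{\on{Shv}}\nc{\Vect}{\on{Vect}}\nc{\Av}{\on{Av}}\nc{\Se}{\on{Se}}
\nc{\Id}{\on{Id}}\nc{\DL}{\on{DL}}\nc{\FT}{\on{FT}}\nc{\Loc}{\on{Loc}}
\nc{\Tot}{\on{Tot}}\nc{\pt}{\on{pt}}\nc{\pr}{\on{pr}}\nc{\Hom}{\on{Hom}}
\nc{\CHom}{\mathcal{H}om}\nc{\Hhom}{\underline{\on{Hom}}}

\title[The Deligne-Lusztig complex and second adjointness]
{The Deligne-Lusztig complex and second adjointness for $(\mathfrak g,K)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Duality and adjunction for real groups}

\sssec{}

For a reductive $p$-adic group, both adjoints of a Jacquet functor are parabolic inductions. This is Bernstein's second adjointness. Moreover, by \cite{BBK}, the inverse of the Serre functor is the Deligne-Lusztig complex, whose terms are inductions of Jacquet modules.

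Gaitsgory and Yom Din \cite{GY} proposed an archimedean counterpart. Let $G$ be a connected reductive group, $H\subset G$ a spherical subgroup and $\chi$ a central character. They prove that on the derived category $\gmod^H_\chi$ the pseudo-identity functor $\PsId$ is inverse to the Serre functor $\Se$. For a symmetric subgroup $K=G^\theta$ they deduce that $\PsId$ is, up to a line, the composition of the cohomological and contragredient dualities. They leave two problems open:

\medskip

\noindent(I) Prove the ``2nd adjointness'' conjecture for the Casselman-Jacquet functor of a minimal parabolic (\cite[Conjecture 4.4.5]{CGY}, \cite[Conjecture 4.2.2]{GY}).

\medskip

\noindent(II) Express $\PsId$ as a Deligne-Lusztig complex, or through a wonderful compactification (\cite[Sect.~0.2.3]{GY}).

\sssec{}

The closest earlier results are the following.

On abelian categories over $\BC$, problem (I) amounts to the non-degeneracy of Casselman's pairing. This was proved using asymptotics of matrix coefficients \cite{Ca,Mi,HS}; see \cite{Y1} for an account and for a tempered version. For a minimal parabolic, the Casselman-Jacquet functor is a nearby cycles functor \cite{ENV} and a composition of two averaging functors \cite{CY,CGY}.

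As for (II), T.-H.~Chen \cite{Ch} expressed $\PsId$ for symmetric $K$ as a composition of two Matsuki functors. For category $\CO$ the Serre functor is the full twist \cite{BBM}; see \cite{HL} for a relative version. For conjugation-equivariant D-modules on $G$, a Deligne-Lusztig filtration on $\PsId$ is constructed in \cite{Y2}.

\ssec{The present work}

\sssec{}

We solve both problems, for all $\chi$ and all $\theta$-split parabolics, and we extend the answers to spherical subgroups. The ground field is $\BC$ until Sect.~\ref{ss:field}. Let $X$ be the flag variety, $n=\dim X$, and let $r$ be the rank of $G$.

Let $P=MN$ be $\theta$-split, i.e., $P^-=\theta(P)=MN^-$ is opposite to $P$. Set $K_M=K\cap M$. For a reductive group $L$ let $\ell_L$ be the shifted character $\det(\on{Lie}L)[\dim L]$, and put $\ell_P=\ell_K\otimes\ell_{K_M}^{-1}$. Omitting forgetful functors from the notation, consider the Casselman-Jacquet functor
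$$J_P=\Av^{N^-}_!\circ\Av^N_*:\gmod^K_\chi\to\gmod^{K_MN^-}_\chi$$
and the two induction functors going the other way,
$$I^*_P=\Av_*^{K/K_M}(\ell_P\otimes-),\qquad I^!_P=\Av_!^{K/K_M}(\ell_P^{-1}\otimes-).$$

\begin{mainthm}\label{t:A}
The functor $I^*_P$ is left adjoint to $J_P$, and $I^!_P$ is right adjoint to $J_P$.
\end{mainthm}

For minimal $P$ this is the conjecture in (I). Its reformulations in \cite[Sects.~4.2 and 4.3]{GY} follow, including the compatibility of $J_P$ with contragredient duality.

\begin{mainthm}\label{t:B}
Let $z$ be the dimension of the $\theta$-split part of the center of $G$. On $\gmod^K_\chi$ we have
$$\PsId\simeq\Tot\Big(\Id\to\bigoplus_{\on{cork}P=1}I^!_PJ_P\to\bigoplus_{\on{cork}P=2}I^!_PJ_P\to\cdots\Big)[r-z].$$
Here $P$ runs over the standard $\theta$-split parabolics, $\on{cork}$ is the split corank, and $\Id$ is in degree $0$.
\end{mainthm}

\sssec{}

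Now let $H$ be any spherical subgroup. A smooth complete toroidal embedding of $Y=H\backslash G$, for example a wonderful one, gives a nearby cycles functor $\Psi_\tau$ for each cone $\tau$ of its fan. These assemble into a complex $\DL$ with $\bigoplus_{\dim\tau=i}\Psi_\tau^R\Psi_\tau$ in degree $i$, where $\Psi_\tau^R$ is the right adjoint. Let $\FT$ be the full twist, i.e., the square of the long Radon transform on $X$.

\begin{mainthm}\label{t:C}
{\em(a)} For every spherical $H$ and every twisting $\lambda$, on $\Dmod_\lambda(H\backslash X)$ we have
$$\Se\simeq\DL\circ\FT[2\dim Y-r].$$
{\em(b)} If $H$ is reductive, then $\PsId\simeq\DL[r]$, both on $\Dmod_\lambda(H\backslash X)$ and on $\gmod^H_\chi$.
\end{mainthm}

For $H$ a Borel subgroup $\DL=\Id$, and (a) is the equivariant form of the theorem of \cite{BBM}. Theorem \ref{t:A} also extends to reductive spherical $H$, for parabolics $P$ such that $HP$ is open and $H\cap P$ is reductive (Theorem \ref{t:2nd}).

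\sssec{}

Here is what we do not prove. Over $\BC$ our isomorphisms are determined by the choice of a compact form of $G$. Over an arbitrary algebraically closed field of characteristic $0$ we obtain Theorem \ref{t:A}, and a filtered form of Theorem \ref{t:B}, by specialization, so we make no claim of canonicity there. We also do not compare our duality isomorphism with Casselman's analytic pairing.

\ssec{The method}

\sssec{}

The central result is Theorem \ref{t:antipode}. For reductive $H$ it says that $\Se$ is the long Radon transform followed by the antipodal map of $X$, up to a shift and a sign character. In particular, $\Se$ is a square root of the shifted full twist. We determine exactly which spherical subgroups satisfy the corresponding formula.

Barlet and Kashiwara \cite{BaK} found that contragredient duality of Harish-Chandra modules is a real analytic operation on $X$. Hermitian forms invariant under the compact form are central to \cite{ScV,DV}. Theorem \ref{t:antipode} can be viewed as a derived counterpart of these ideas. Its proof is topological, and the non-degeneracy comes from Artin vanishing.

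\sssec{}

The second tool is that a vanishing statement which is stable under intertwining functors can be checked at the generic point of $X$. The idea comes from Beilinson and Bernstein's proof of the submodule theorem \cite{BB}. We use it to control sheaves at the boundary of a toroidal embedding. The resolution by boundary strata is modelled on \cite{BBK}.

\ssec{Organization of the paper}

Sect.~\ref{s:prelim} contains preliminaries. In Sect.~\ref{s:antipode} we compute the Serre functor. Second adjointness is proved in Sect.~\ref{s:2nd}, and the Deligne-Lusztig complex is treated in Sect.~\ref{s:DL}. These sections deal with sheaves. In Sect.~\ref{s:g} we pass to $\fg$-modules and to other fields.

\ssec{Notation and conventions}

\sssec{}

Our conventions on DG categories are those of \cite{GY}. We write $\CHom$ for the Hom complex and $\Hhom$ for the sheaf Hom. ``Finite-dimensional'' refers to total cohomology.

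Let $U\subset G$ be a maximal compact subgroup and $\sigma$ the anti-holomorphic involution fixing it. For $H\subset G$ put $U_H=U\cap H$ and $H^\sigma=\sigma(H)$. Let $B$ be a Borel subgroup, $B^-=B^\sigma$ and $T=B\cap B^-$. Thus $X=G/B=U/U_T$.

\sssec{}

By $\Shv$ we mean the DG category of all sheaves of $\BC$-vector spaces on a finite-dimensional locally compact space, or on a quotient of one by a Lie group. Verdier duality is $\BD$, and $\BD'=\Hhom(-,\BC)$. Forgetful functors are $*$-pullbacks, with left and right adjoints $\Av_!$ and $\Av_*$.

A twisting $\lambda$ gives a multiplicative rank one local system on $T$, hence on $B$ and $B^-$. The subscript $\lambda$ denotes equivariance against it. This local system is determined by its restriction to $U_T$, so it is preserved by $\sigma$.

\section{Sheaves on the flag variety}\label{s:prelim}

In this section we set up the categories and prove two vanishing lemmas.

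\ssec{The categories}

\sssec{}

For $H$ spherical and $Y=H\backslash G$, set
$$\bC(H)=\Shv_\lambda(H\backslash X)=\Shv_\lambda(Y/B).$$
Its objects are locally constant along the finitely many orbits. We call an object constructible if its stalks are finite-dimensional.

The $!$-direct images of $\BC$ along the maps $\pt\to H\backslash X$ are constructible. They corepresent the $!$-fibers, so they are compact generators. The corresponding D-modules compactly generate $\Dmod_\lambda(H\backslash X)$, whose coherent objects are regular holonomic. Hence the Riemann-Hilbert correspondence extends to an equivalence
$$\Dmod_\lambda(H\backslash X)\simeq\bC(H),$$
compatible with averaging.

We use the perverse t-structure, normalized on $X$. It is separated and compatible with filtered colimits, and every object of its heart is a union of objects of finite length. The condition $\CG\in\bC(H)^{\geq0}$ can be tested by mapping compact objects of $\bC(H)^{\leq0}$ to $\CG$.

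\sssec{}\label{sss:GY}

We need two results from \cite{GY}, valid for stacks with finitely many points.

\medskip

\noindent--The functors $\Se$ and $\PsId$ are mutually inverse equivalences \cite[Theorem 2.1.5]{GY}.

\noindent--An object $\CF$ is compact if and only if $\CHom(\CE,\CF)$ is finite-dimensional for all constructible $\CE$ \cite[Lemma 2.2.2]{GY}.

\medskip

It follows that for $\CF$ compact and $\CE$ constructible,
\begin{equation}\label{e:Serre}
\CHom(\CF,\Se(\CE))\simeq\CHom(\CE,\CF)^*.
\end{equation}
Indeed, for compact $\CE$ this is the definition of $\Se$. Dualizing and passing to colimits gives $\CHom(\CF,\Se(\CE))^*\simeq\CHom(\CE,\CF)$ for all $\CE$. For constructible $\CE$ the right side is finite-dimensional, so we may dualize back.

\begin{lem}\label{l:norm}
Let $L$ be a compact Lie group, and let $\ell_L$ be its orientation character shifted by $[\dim L]$. Let $V\in\Shv(\pt/L)$ be constructible. Assume that $\CHom(\rho,V^*)$ is finite-dimensional for all constructible $\rho$. Then, naturally in $V$,
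$$\Gamma(\pt/L,V)\simeq\Gamma(\pt/L,V^*\otimes\ell_L^{-1})^*.$$
\end{lem}

\begin{proof}
By the criterion above, applied to the complexification of $L$, the object $V^*$ is compact. Hence so is $V$. The right side is the complex of homotopy coinvariants of $V\otimes\ell_L$. The norm map from it to the left side is an isomorphism on the generator $C_\bullet(L)$, by Poincar\'e duality. So it is an isomorphism on all compact objects.
\end{proof}

\ssec{Intertwining functors}

\sssec{}

For a simple reflection $s$, let $\pi_s$ be the corresponding $\mathbb P^1$-fibration of $X$. Let $p_1,p_2$ be the projections from the variety of pairs of distinct points in a fiber of $\pi_s$. For any space $S$ we have functors
$$\Delta_s=p_{2!}p_1^*,\ \ \nabla_s=p_{2*}p_1^!:\quad\Shv_\lambda(S\times X)\to\Shv_{s\lambda}(S\times X).$$
The functor $\Delta_s$ is convolution with an invertible kernel (see \cite{BB,BBM}). It is therefore an equivalence, and its inverse is its right adjoint $\nabla_s$.

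Both functors commute with $f^*,f_!,f_*,f^!$ for maps $f$ of the parameter spaces, and with averaging for subgroups of $G$. For $f^*$ and $f_!$ this is base change for $\Delta_s$, and the rest follows by passing to inverses and adjoints. For $\CE\in\Shv(S)$, Verdier duality gives
\begin{equation}\label{e:HomHecke}
\Hhom(\Delta_s\CF,\pr_S^!\CE)\simeq\nabla_s\Hhom(\CF,\pr_S^!\CE).
\end{equation}

\sssec{}

For a right $G$-space $Z$, the correspondence $Z/B\leftarrow Z/T\to Z/B^-$ defines averaging functors
$$R_!,R_*:\Shv_\lambda(Z/B)\to\Shv_\lambda(Z/B^-),$$
and likewise $R^-_!,R^-_*$ in the other direction. Up to a shift and translation by $w_0$, the functor $R_!$ is a composition of functors $\Delta_s$. So it is an equivalence with inverse $R^-_*$, and similarly $R^-_!$ is inverse to $R_*$. Put $\FT=R^-_*R_*$. The isomorphism $\Id\simeq R^-_*R_!$ gives
\begin{equation}\label{e:BtoT}
\CHom_{Z/B}(\CF,\CG)\simeq\CHom_{Z/T}(\CF,R_!\CG).
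\end{equation}

On the homogeneous space $Y$, every $B$-orbit is transversal to every $B^-$-orbit, since $\mathfrak b+\mathfrak b^-=\fg$. By \cite[Proposition 5.4.14]{KS}, for constructible $\CF,\CG\in\bC(H)$ we obtain
\begin{equation}\label{e:transv}
\Hhom(\CF,R_!\CG)\simeq\BD'\CF\otimes R_!\CG\quad\text{on }Y/T.
\end{equation}

\ssec{Two vanishing lemmas}

In both lemmas the members of a class may have different twistings, and need not be constructible.

\begin{lem}\label{l:generic}
Let $\CO\subset S\times X$ be a subset whose fiber over each point of $S$ contains a non-empty Zariski open set. Suppose that a class of twisted sheaves on $S\times X$ is stable under all $\Delta_s$, up to shift. If its members have zero stalks on $\CO$, then they are zero.
\end{lem}

\begin{proof}
By base change we may take $S=\pt$. Let $Z\neq X$ be the Zariski closure of the set of points at which some member has a non-zero stalk. Suppose that $Z$ is non-empty, and let $Z_0$ be a component of maximal dimension.

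Any two points of $X$ are joined by a chain of fibers of the maps $\pi_s$. So for some $s$ the irreducible variety $\pi_s^{-1}\pi_s(Z_0)$ is strictly larger than $Z_0$, and hence is not contained in $Z$. Thus for $v$ in a dense open subset of $\pi_s(Z_0)$, the line $\pi_s^{-1}(v)$ meets $Z$ in a finite set.

Choose $x\notin Z$ on such a line. For a member $\CE$, the stalk of $\Delta_s\CE$ at $x$ is zero. It is also the direct sum of the stalks of $\CE$ over that finite set. Hence all members vanish on a fixed dense open subset of $Z_0$. This contradicts the definition of $Z$.
\end{proof}

\begin{lem}\label{l:closed}
Let $P=MN$ be a parabolic and $\iota:X_M\to X$ its closed orbit. Suppose that a class of $N$-equivariant twisted sheaves on $X$ is stable under all $\nabla_s$. If $\iota^!$ kills its members, then they are zero.
\end{lem}

\begin{proof}
We may assume $B\subset P$. Suppose that some member is non-zero. Among the $P$-orbits to which some member $\CE$ has non-zero $!$-restriction, take one of minimal dimension, $O=PwB/B$. Here $w\neq1$ is minimal in its coset $W_Mw$.

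Choose $s$ with $ws<w$, and put $O'=PwsB/B$. The map $\pi_s$ defines an $\mathbb A^1$-fibration $q:O\to O'$, whose fibers lie in $N$-orbits. By base change, $(\nabla_s\CE)|^!_{O'}\simeq q_*(\CE|^!_O)$. This is non-zero, because $\CE|^!_O$ is constant along the fibers of $q$. That contradicts minimality.
\end{proof}

\section{The Serre functor and the antipode}\label{s:antipode}

In this section we compute $\Se$ in terms of the compact form.

\ssec{The statement}

\sssec{}

Conjugate the spherical subgroup $H$ so that $U_H$ is a maximal compact subgroup of $H$. Put $\ell_H=\ell_{U_H}$, a shifted character of $\pi_0(H)$. For reductive $H$ this agrees with our earlier notation.

The involution $\sigma$ identifies $H\backslash G/B^-$ with $H^\sigma\backslash G/B$. Define
$$\sA=\sigma_*\circ R_*:\bC(H)\to\bC(H^\sigma),\qquad \Upsilon_H=\Av_*^{H/U_H}:\bC(H^\sigma)\to\bC(H).$$
The functor $\sA$ is an equivalence with inverse $\sigma_*R_!$, and $\sA^2\simeq\FT$. It intertwines averaging for a subgroup with averaging for its image under $\sigma$. In particular $\sA\Upsilon_{H^\sigma}\simeq\Upsilon_H\sA$.

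If $H$ is reductive, then $H^\sigma=H$ and $\Upsilon_H=\Id$, since $H/U_H$ is contractible.

\begin{thm}\label{t:antipode}
The functor $\Upsilon_H$ is an equivalence if and only if there is an isomorphism of endofunctors of $\bC(H)$
$$\Se\simeq(\ell_H^{-1}\otimes-)\circ\Upsilon_H\circ\sA[2n].$$
\end{thm}

\begin{cor}\label{c:square}
If $H$ is reductive, then $\Se\simeq(\ell_H^{-1}\otimes-)\circ\sA[2n]$ and $\Se^2\simeq\FT[4n-2\dim H]$.
\end{cor}

\ssec{Proof of Theorem \ref{t:antipode}}

The ``if'' direction is clear, as $\Se$ and $\sA$ are equivalences. Assume that $\Upsilon_H$ is an equivalence. Then so is $\Upsilon_{H^\sigma}$, and its inverse is its left adjoint $\Av_!^{H/U_H}$. We must show that the auto-equivalence
$$\Phi=(\ell_H\otimes-)\circ\Se\circ\Av_!^{H/U_H}\circ\,\sigma_*R_![-2n]$$
is isomorphic to the identity.

\sssec{Step 1: a map $\beta:\Id\to\Phi$}

Let $\CF$ be compact and $\CG$ constructible. Put $\CG'=\sigma_*R_!\CG$. The sheaf $\CP=\BD'\CF\otimes R_!\CG$ on $H\backslash G/T$ is untwisted. Let $\CK$ be its direct image along the proper map $G/U_T\to G/U$. Since $H/U_H$ and $T/U_T$ are contractible, \eqref{e:BtoT} and \eqref{e:transv} give
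$$\CHom(\CF,\CG)\simeq\Gamma\big(\pt/U_H,\Gamma(G/U,\CK)\big).$$

As $\sigma$ is the identity on $U$, the stalk of $\CK$ at the base point is
$$W=\Gamma(U/U_T,\CP)=\Gamma(X,\BD'\CF\otimes\CG').$$
By Verdier duality, $W^*=\CHom_X(\CG',\CF)[2n]$. Thus for constructible $\rho$ on $\pt/U_H$ we have
$$\CHom(\rho,W^*)\simeq\CHom\big(\rho\otimes\Av_!^{H/U_H}\CG',\CF\big)[2n].$$
This is finite-dimensional by Sect.~\ref{sss:GY}. Lemma \ref{l:norm} and \eqref{e:Serre} now yield
$$\Gamma(\pt/U_H,W)\simeq\CHom\big(\Av_!^{H/U_H}\CG',\ell_H^{-1}\otimes\CF\big)^*[-2n]\simeq\CHom(\CF,\Phi\CG).$$

So the restriction map
\begin{equation}\label{e:res}
\Gamma(G/U,\CK)\to W
\end{equation}
defines a map $\beta_\CG:\CG\to\Phi\CG$, natural in constructible $\CG$. Both functors are continuous and compact objects are constructible. Hence $\beta$ extends to a natural transformation on $\bC(H)$.

\sssec{Step 2: unique continuation}

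Assume in addition that $\CF\in\bC(H)^{\leq0}$ and that $\CG$ is perverse. We claim that the cone of \eqref{e:res} lies in degrees $\geq0$.

The object $\sigma_*\CG$ is an algebraically constructible twisted perverse sheaf on $G/B^-$. Consider the maps
$$G\overset{\pr}\longleftarrow G\times G/T\overset{\mu}\longrightarrow G/B\times G/B^-,\qquad\mu(g,hT)=(hB,ghB^-),$$
and the constructible complex
$$\CM=\pr_!\,\mu^*(\BD\CF\boxtimes\sigma_*\CG)$$
on $G$. The twistings cancel on $G\times G/T$.

Let us first push forward along $G\times G/T\to G\times X$. We find that $\CM$ is the direct image to $G$ of the sheaf $(g,x)\mapsto(\BD'\CF)_x\otimes\CG'_{gx}$ on $G\times X$. On the other hand, for $g\in G$ and $u\in U$ we have
$$\CP_{gu}=(\BD'\CF)_{gu}\otimes\CG'_{\sigma(g)u}.$$
Substituting $x=guB$ and using proper base change, we see that the pullback of $\CK$ to $G$ is the pullback of $\CM$ along $g\mapsto\sigma(g)g^{-1}$.

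The map $\mu$ is smooth of relative dimension $d=\dim G$, and $\pr$ is affine. The complex $\BD\CF\boxtimes\sigma_*\CG$ lies in perverse degrees $\geq0$. By Artin vanishing \cite[Corollaire 4.1.2]{BBD}, $\CM$ lies in perverse degrees $\geq d$. So its $!$-restriction to a stratum of codimension $c$ lies in ordinary degrees $\geq c$.

Therefore $\CM$ lies in ordinary degrees $\geq0$, and $\CH^0(\CM)$ has no non-zero local sections supported on a proper subvariety. Also, $\CH^0(\CM)$ is locally constant off a proper subvariety, and removing such a subvariety does not disconnect a connected open set. It follows that a section of $\CH^0(\CM)$ over a connected open set is zero as soon as one of its germs is zero.

Consequently, for a section of any pullback of $\CH^0(\CM)$, the set of points with zero germ is open and closed. Since $G$ is connected, \eqref{e:res} is injective on $H^0$. Both of its terms lie in degrees $\geq0$, and the claim follows.

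\sssec{Step 3: the cone of $\beta$ is left t-exact}

Take $U_H$-invariants in Step 2 and let $\CF$ vary. We obtain $\on{Cone}(\beta_\CG)\in\bC(H)^{\geq0}$ for every perverse $\CG$ of finite length. Every object of $\bC(H)^{\geq0}$ is built from such $\CG$ by shifts to the right, extensions and filtered colimits. So the same holds for all $\CG\in\bC(H)^{\geq0}$.

\sssec{Step 4: conclusion}

We use injective objects as in \cite[Sect.~C.5.7]{Lu}. Let $I_0$ be the injective hull of a simple object of the heart. By Brown representability there is $I\in\bC(H)$ with
$$\Hom(\CE,I)=\Hom(H^0(\CE),I_0)\quad\text{for all }\CE.$$
Then $I\in\bC(H)^{\geq0}$, and the ring $\on{End}(I)=\on{End}(I_0)$ is local.

Let $C$ be the cone of $\beta_I$. By Step 3, $H^{-1}(C)=0$, so the connecting map $C\to I[1]$ vanishes. Thus $\Phi I\simeq I\oplus C$. But $\Phi I$ is indecomposable, because $\Phi$ is an equivalence. Hence $\beta_I$ is an isomorphism.

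Now let $\CE$ be arbitrary. By naturality, the composition
$$\CHom(\CE,I)\overset{\sim}\to\CHom(\Phi\CE,\Phi I)\overset{-\circ\beta_\CE}\longrightarrow\CHom(\CE,\Phi I)$$
is $\beta_I\circ-$, which is an isomorphism. So $\CHom(\on{Cone}(\beta_\CE),I)=0$ for all $I$ as above. Then all cohomologies of this cone vanish, and $\beta_\CE$ is an isomorphism. \qed

\ssec{The condition is not automatic}

The following example is not used later. Let $G=PGL_3$, with $U$ the unitary form and $B$ upper triangular. Let $H$ be generated by $T_1=\check\rho(\BG_m)$ and the unipotent elements $u\in B$ with $u_{12}+u_{23}=0$.

Write $(x,y,t)=(u_{12},u_{23},u_{13})$. The open $H$-orbit $O=\{uw_0B: x+y\neq0\}$ is free, and every other orbit contains a $T$-fixed point. So for generic $\lambda$ we have $\bC(H)\simeq\Vect$, generated by a clean rank one local system on $O$. The same holds for $H^\sigma$ and its open orbit $O'$. Therefore $\Upsilon_H$ is tensor product with the cohomology of a rank one local system on $(O\cap O')/T_1$.

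Inside $O$, the set $O'$ is given by $t(t-xy)\big(t(y-x)-xy^2\big)\neq0$. Normalize $x+y=1$ and project to the $x$-line. The fibers have Euler characteristic $-2$, except over $x=0,1,\frac12$, where it is $0,0,-1$. The total is $(-2)(-2)-1=3$. Hence $\Upsilon_H$ is not an equivalence.

\section{Second adjointness}\label{s:2nd}

In this section $H$ is reductive and spherical, and $P$ is a parabolic such that $HP$ is open and $H_M:=H\cap P$ is reductive.

\ssec{The long intertwining functor}

\sssec{}

Choose $U$ so that $H$ and $H_M$ are $\sigma$-stable. Put $P^-=P^\sigma$ and $M=P\cap P^-$, so that $H_M=H\cap M$. Take $B\subset P$, and let $\gamma$ be a central cocharacter of $M$ that defines $P$. Thus conjugation by $\gamma(t)$ contracts $N$ as $t\to0$. Applying $\sigma$, we see that $P^-$ satisfies the same hypotheses.

A symmetric subgroup $K$ with a $\theta$-split $P$ is an example. Let $A_M$ be the $\theta$-split part of the center of $P\cap\theta(P)$, and take $U$ to be $\theta$-stable and to contain the compact form of $A_M$. Then $P^\sigma=\theta(P)$.

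\sssec{}\label{sss:mon}

The group $H_M$ has finitely many orbits on $X_M=P/B$, so $H_MN$ and $H_MN^-$ are spherical. The connected group $\gamma(\BG_m)$ normalizes them, and hence preserves each of their orbits. Thus objects of $\bC(H_MN)$ and $\bC(H_MN^-)$ are locally constant along the orbits of $\gamma$. Set
$$\Upsilon=\Upsilon_{H_MN}=\Av^N_*,\qquad\Upsilon^-=\Upsilon_{H_MN^-}=\Av^{N^-}_*.$$
The next lemma is familiar (cf.\ \cite[Proposition 1.4.2]{CGY}). We prove it in the generality that we need.

\begin{lem}\label{l:Ups}
The functors $\Upsilon$ and $\Upsilon^-$ are equivalences, with inverses $\Av_!^{N^-}$ and $\Av^N_!$.
\end{lem}

\begin{proof}
For $\CE\in\bC(H_MN)$ consider the unit $\CE\to\Upsilon\Av_!^{N^-}\CE$. Its cones form a class stable under the $\nabla_s$, so by Lemma \ref{l:closed} we may test it after applying $\iota^!$.

Since $N$ acts trivially on $X_M$, we have $\iota^!\Av^N_*\simeq\iota^!$. Let $p:N^-\times X_M\to X_M$ be the projection from the open $P^-$-orbit. On this orbit $\Av_!^{N^-}=p^!p_!$. So our map becomes $\iota^!\CE\to p_!\CE$. This is an isomorphism by the contraction principle \cite[Proposition 3.7.5]{KS}, as $\CE$ is conic for $\gamma(\BR_{>0})$.

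Thus $\Av_!^{N^-}$ is fully faithful, and by symmetry so is $\Av_!^N$. By Verdier duality, $\Upsilon$ is fully faithful on constructible objects. So the counit $\Av_!^{N^-}\Upsilon\to\Id$ is an isomorphism on constructible objects, and hence everywhere by continuity. The case of $\Upsilon^-$ is symmetric.
\end{proof}

\ssec{The Casselman-Jacquet functor as a limit}

\sssec{}

For $\CF\in\bC(H)$, let $\bF$ be its pullback along
$$(0,1]\times X\to X,\qquad(t,x)\mapsto\gamma(t)^{-1}x.$$
It is $H_M$-equivariant. Let $j$ and $i$ be the inclusions of $(0,1]\times X$ and $\{0\}\times X$ into $[0,1]\times X$. Define
$$J\CF=i^*j_*\bF.$$
For symmetric pairs and minimal $P$, the following is proved in \cite{ENV,CY}.

\begin{prop}\label{p:J}
The functor $J$ takes values in $\bC(H_MN^-)$, and
$$J\simeq\Upsilon^{-1}\circ\Av^N_*\simeq\Upsilon^-\circ\Av^N_!.$$
\end{prop}

\begin{proof}
For $v\in N^-$ put $v_t=\gamma(t)^{-1}v\gamma(t)$. Since $HP$ is open, there is a ball $V\subset N^-$ around $1$, stable under $v\mapsto v_t$ for $0<t\leq1$, and a continuous map $\eta:V\to H$ with $\eta(1)=1$ and $\eta(v)=v\,p(v)$, $p(v)\in P$. Set
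$$h_t(v)=\gamma(t)\eta(v_t)\gamma(t)^{-1}=v\cdot\gamma(t)p(v_t)\gamma(t)^{-1}.$$
This extends continuously to $t=0$, with $h_0(v)=v$.

Consider the two maps $[0,1]\times V\times X\to[0,1]\times X$ given by the projection and by $a(t,v,x)=(t,h_t(v)x)$. They differ by a homeomorphism of the source. By $H$-equivariance of $\CF$, the two pullbacks of $\bF$ are isomorphic. Hence so are the two pullbacks of $j_*\bF$, and those of $j_!\bF$. Taking $t=0$, we see that $J\CF$ is locally constant along $N^-$-orbits. It is therefore $N^-$-equivariant.

Let $q:[0,1]\times X\to X$ be the projection. We have a triangle
$$q_*j_!\bF\to q_*j_*\bF\to J\CF.$$
The sheaf $\Av^N_*\bF$ is the family of translates of $\Av^N_*\CF$ by $\gamma(t)$. This family is constant by Sect.~\ref{sss:mon}. So $\Av^N_*q_*j_*\bF\simeq\Av^N_*\CF$.

We claim that $\Av^N_*q_*j_!\bF=0$. As $\CF$ and $\lambda$ vary, these objects form a class stable under the $\nabla_s$. By Lemma \ref{l:closed}, it suffices to show that $q_*\iota^!j_!\bF=0$. The map $a$ identifies $[0,1]\times V\times X_M$ with an open neighborhood of $[0,1]\times X_M$. In these coordinates $j_!\bF$ is constant along $V$. Since $\gamma$ acts trivially on $X_M$, we obtain
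$$\iota^!j_!\bF\simeq\BC_{(0,1]}\boxtimes\iota^*\CF[-2\dim N].$$
The claim follows from $\Gamma([0,1],\BC_{(0,1]})=0$.

We conclude that $\Upsilon J\simeq\Av^N_*$, which is the first isomorphism. In particular, $J$ is continuous. Since $i^*j_*\simeq i^!j_![1]$, the functor $J$ commutes with Verdier duality on constructible objects. Dualizing $J\simeq\Av_!^{N^-}\Av_*^N$ gives the second isomorphism on such objects, and hence on all objects.
\end{proof}

\ssec{The two adjoints}

Put $\ell=\ell_H\otimes\ell_{H_M}^{-1}$.

\begin{thm}\label{t:2nd}
The left and right adjoints of $J:\bC(H)\to\bC(H_MN^-)$ are
$$J^L\simeq\Av_*^{H/H_M}(\ell\otimes-),\qquad J^R\simeq\Av_!^{H/H_M}(\ell^{-1}\otimes-).$$
\end{thm}

\begin{proof}
Proposition \ref{p:J} gives
\begin{equation}\label{e:adjoints}
J^L\simeq\Av_!^{H/H_M}\circ\Upsilon,\qquad J^R\simeq\Av_*^{H/H_M}\circ(\Upsilon^-)^{-1}.
\end{equation}
These functors are continuous, and $J^L$ preserves compactness. For compact $\CE$ we have
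$$\CHom(\CF,\Se J^L\CE)\simeq\CHom(\CE,J\CF)^*\simeq\CHom(\CF,J^R\Se\CE).$$
So $\Se\circ J^L\simeq J^R\circ\Se$.

By Lemma \ref{l:Ups}, Theorem \ref{t:antipode} applies to $H_MN^-$. It also applies to $H$. Using it once for each, we get
\begin{align*}
J^R\Se\CE&\simeq\Av_*^{H/H_M}(\ell_{H_M}^{-1}\otimes\sA\CE)[2n]\\
&\simeq\sA\Av_*^{H/H_M}(\ell_{H_M}^{-1}\otimes\CE)[2n]\simeq\Se\Av_*^{H/H_M}(\ell\otimes\CE).
\end{align*}
Cancelling $\Se$ gives the formula for $J^L$.

For $P^-$ in place of $P$, that formula reads $\Av_!^{H/H_M}\Upsilon^-\simeq\Av_*^{H/H_M}(\ell\otimes-)$. Substituting this into \eqref{e:adjoints} gives the formula for $J^R$.
\end{proof}

\section{The Deligne-Lusztig complex}\label{s:DL}

In this section $H$ is an arbitrary spherical subgroup and $Y=H\backslash G$.

\ssec{Behavior at the boundary}

\sssec{}

Choose a smooth complete toroidal embedding $\ol Y$ of $Y$. Its fan $\Sigma$ subdivides the valuation cone $\CV$. We use the following standard facts (see \cite[Sects.~29--30]{Ti} and \cite[Sect.~2.4]{SaV}).

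\medskip

\noindent--The boundary is a divisor with simple normal crossings. Its strata are the $G$-orbits, and they are indexed by the cones $\tau\in\Sigma$.

\noindent--There is a $B$-stable Zariski open subset $\ol Y{}^\circ$ which meets every $G$-orbit, and meets $Y$ in the open $B$-orbit.

\noindent--In the normal bundle to the orbit $\tau$, the complement of the coordinate hyperplanes is a spherical homogeneous space $Y_\tau=H_\tau\backslash G$, the boundary degeneration.

\sssec{}

Let $\wt Y$ be the real oriented blow-up of $\ol Y$ along the boundary components, and let $j:Y\to\wt Y$ be the inclusion. This is a compact manifold with corners, with a $G$-action. Its open faces are $F_\tau=Y_\tau/\BR_{>0}^{\dim\tau}$.

The torus that scales the normal directions preserves every $B$-orbit in $Y_\tau$. So pullback identifies $\Shv_\lambda(F_\tau/B)$ with $\bC(H_\tau)$. Define
$$\Psi_\tau:\bC(H)\to\bC(H_\tau),\qquad\Psi_\tau\CF=(j_*\CF)|_{F_\tau}.$$
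This functor preserves constructibility. We write $\wt\CF$ for $j_*\CF$ regarded as a $G$-equivariant twisted sheaf on $\wt Y\times X$.

\begin{prop}\label{p:boundary}
{\em(a)} The functor $j_*$ is continuous on $\bC(H)$.

{\em(b)} Let $\alpha:S\to\wt Y$ be a continuous map from a topological manifold with boundary. Then $\alpha^*\wt\CF$ has zero $!$-restriction to $\partial S\times X$.

{\em(c)} For constructible $\CF,\CG\in\bC(H)$ we have $\Hhom(j_*\CF,j_!R_!\CG)\simeq j_!\Hhom(\CF,R_!\CG)$ on $\wt Y/T$.
\end{prop}

\begin{proof}
Let $\CO\subset\wt Y\times X$ be the open set of pairs $(y,gB)$ such that $yg$ lies over $\ol Y{}^\circ$. Its fibers over $\wt Y$ are non-empty and Zariski open. The sheaf $\CF$ is locally constant on the open $B$-orbit, and $\wt Y$ is a manifold with corners. Hence $\wt\CF$ is locally constant on $\CO$. Moreover, $\CF\mapsto\wt\CF$ commutes with $\Delta_s$ and $\nabla_s$.

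For (a), the cones of the maps $\bigoplus j_*\CF_i\to j_*\bigoplus\CF_i$ vanish on $\CO$. For (b), the $!$-restrictions in question vanish over $\CO$, since a locally constant sheaf has zero $!$-restriction to the boundary of a manifold. Both classes are stable under the $\Delta_s$, and Lemma \ref{l:generic} applies.

For (c), fix a sheaf $\CE$ on $Y$ and consider
$$\CQ(\CF)=\Hhom(\wt\CF,\pr_{\wt Y}^*j_!\CE).$$
On $\CO$ it equals $\BD'\wt\CF\otimes\pr_{\wt Y}^*j_!\CE$, which has zero stalks over $\partial\wt Y$. By \eqref{e:HomHecke}, $\Delta_s\CQ(\CF)\simeq\CQ(\nabla_s\CF)$. So Lemma \ref{l:generic} shows that $\CQ(\CF)$ vanishes on all of $\partial\wt Y\times X$.

Now let $\CE$ be the sheaf underlying $R_!\CG$. It is equivariant for the unipotent radical $N_B^-$ of $B^-$. On the open subset $\wt Y\times N_B^-\subset\wt Y\times X$, both $\wt\CF$ and $\pr_{\wt Y}^*j_!\CE$ are pullbacks along the action map to $\wt Y$. So there $\CQ(\CF)$ is the pullback of $\Hhom(j_*\CF,j_!R_!\CG)$. The latter therefore vanishes on $\partial\wt Y$.
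\end{proof}

\begin{lem}\label{l:Psi}
The functor $\Psi_\tau$ has a continuous right adjoint $\Psi_\tau^R$.
\end{lem}

\begin{proof}
It is continuous by Proposition \ref{p:boundary}(a), so we must show that it preserves compactness. Let $\CR\in\Shv(\pt/B)$ be compact. Tensoring by $\CR$ takes constructible objects of $\bC(H_\tau)$ to compact ones. Indeed, for the standard generator $\CR$ the result is the $!$-direct image of a constructible complex along $Y_\tau\to Y_\tau/B$.

The constant sheaf on $\pt/B$ is a filtered colimit of compact objects. So a compact $\CF$ is a retract of some $\CF\otimes\CR$. Then $\Psi_\tau\CF$ is a retract of $\Psi_\tau(\CF)\otimes\CR$.
\end{proof}

\ssec{The complex}

\sssec{}

Let $j_*^R$ be the right adjoint of $j_*:\bC(H)\to\Shv_\lambda(\wt Y/B)$. By Proposition \ref{p:boundary}(b), the restriction of $j_*\CG$ to the closed face $\ol F_\tau$ is the $*$-extension of $\Psi_\tau\CG$. Hence
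$$\CHom(j_*\CF,j_*\CG\otimes\BC_{\ol F_\tau})\simeq\CHom(\Psi_\tau\CF,\Psi_\tau\CG).$$
In other words, $j_*^R(j_*\CG\otimes\BC_{\ol F_\tau})\simeq\Psi_\tau^R\Psi_\tau\CG$. This makes $\tau\mapsto\Psi_\tau^R\Psi_\tau$ a functor on the poset $\Sigma$. The maps out of $\Id$, which corresponds to $\tau=0$, are the units of adjunction.

Orient the cones. The sheaf $j_!\BC$ is resolved by the complex with $\bigoplus_{\dim\tau=i}\BC_{\ol F_\tau}$ in degree $i$. Accordingly, we define
$$\DL=\Tot\Big(\Id\to\bigoplus_{\dim\tau=1}\Psi_\tau^R\Psi_\tau\to\bigoplus_{\dim\tau=2}\Psi_\tau^R\Psi_\tau\to\cdots\Big).$$
This functor is continuous by Lemma \ref{l:Psi}, and
\begin{equation}\label{e:DL}
\CHom(\CF,\DL\CG)\simeq\CHom_{\wt Y/B}(j_*\CF,j_!\CG).
\end{equation}

\begin{thm}\label{t:DL}
On $\bC(H)$ we have $\DL\simeq\Se\circ\FT^{-1}[r-2\dim Y]$. If $H$ is reductive, then $\PsId\simeq\DL[r]$.
\end{thm}

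\begin{proof}
Let $\CF$ and $\CG$ be compact. We combine \eqref{e:DL} with \eqref{e:BtoT} for $Z=\wt Y$, noting that $R_!$ commutes with $j_!$. Then we apply Proposition \ref{p:boundary}(c) and \eqref{e:transv}. Since $\wt Y$ is compact, the result is
$$\CHom(\CF,\DL\CG)\simeq\Gamma(\pt/T,V),\qquad V=\Gamma_c(Y,\BD'\CF\otimes R_!\CG).$$

By Verdier duality, $V^*=\CHom_Y(R_!\CG,\CF)[2\dim Y]$. Therefore
$$\Gamma(\pt/T,V^*)\simeq\CHom(R_!^-R_!\CG,\CF)[2\dim Y]=\CHom(\FT^{-1}\CG,\CF)[2\dim Y].$$
This is finite-dimensional. Every constructible object on $\pt/T$ is a finite extension of shifts of $\BC$, so Lemma \ref{l:norm} applies to $U_T$. It gives
$$\CHom(\CF,\DL\CG)\simeq\CHom(\FT^{-1}\CG,\CF)^*[r-2\dim Y].$$
This proves the first assertion on compact objects, and hence in general.

For reductive $H$, Corollary \ref{c:square} gives $\FT^{-1}\simeq\Se^{-2}[4n-2\dim H]$. Since $\dim Y+\dim H=2n+r$, we obtain $\DL\simeq\Se^{-1}[-r]$.
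\end{proof}

\ssec{The symmetric case}

\sssec{}

Let $H=K$. Let $A$ be a maximal $\theta$-split torus, and choose $B\supset A$ inside a minimal $\theta$-split parabolic. We recall the local structure of $\ol Y$ (see \cite{DP,Ti,SaV}).

The cone $\CV$ is the dominant chamber in $X_*(A)_\BR$. Thus $\CV\simeq\BR^z\times\BR_{\geq0}^m$ for some $m$. Its open faces correspond to the standard $\theta$-split parabolics $P$, and the face of $P$ has dimension $z+\on{cork}P$. The closure of the $A$-orbit of the base point $y_0$ in $\ol Y{}^\circ$ is the toric variety with fan $\Sigma$.

Let $\gamma$ be a cocharacter in the relative interior of $\tau$, and let $P$ be the parabolic that it defines. The path $y_0\gamma(t)^{-1}$ converges in $\wt Y$, as $t\to0^+$, to a point $y_\tau\in F_\tau$. The stabilizer of a lift of $y_\tau$ to $Y_\tau$ is $H_\tau=K_MN^-$. For $\tau\subset\tau'$ and $\gamma'$ in the relative interior of $\tau'$, the path $y_\tau\gamma'(t)^{-1}$ converges to $y_{\tau'}$.

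\begin{prop}\label{p:symm}
We have $\Psi_\tau\simeq J_P$. Moreover, $\DL[z]$ is the total complex of a cubical diagram $P\mapsto I_P^!J_P$.
\end{prop}

\begin{proof}
The path from $y_0$ to $y_\tau$ is fixed pointwise by $K_M$. For $t>0$, the pullback of $\wt\CF$ along it is the sheaf $\bF$ of Sect.~\ref{s:2nd}. By Proposition \ref{p:boundary}(b), its fiber at $t=0$ is $J_P\CF$. So $\Psi_\tau\simeq J_P$ as functors to $K_M$-equivariant sheaves. Among these, $\bC(K_MN^-)$ is a full subcategory. By Theorem \ref{t:2nd}, we get $\Psi_\tau^R\Psi_\tau\simeq I^!_PJ_P$.

Suppose that $\tau\subset\tau'$ give the same $P$. We claim that $\Psi_\tau^R\Psi_\tau\to\Psi_{\tau'}^R\Psi_{\tau'}$ is an isomorphism. The path from $y_\tau$ to $y_{\tau'}$ lies in $\ol F_\tau$ and is fixed pointwise by $K_MN^-$. The pullback of $\wt\CF$ along it is constant in $t$. For $t>0$ this follows from Sect.~\ref{sss:mon}, and at $t=0$ from Proposition \ref{p:boundary}(b).

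Therefore the restriction maps from $\CHom_{\ol F_\tau/B}(j_*\CF,j_*\CG)$ to the $K_MN^-$-equivariant Hom complexes at the two ends of the path differ by an isomorphism. The map at $y_\tau$ is an isomorphism. The map at $y_{\tau'}$ is the transition map in question. This proves the claim.

A diagram indexed by $\Sigma$ is the same as a sheaf on $\CV$ that is constructible with respect to $\Sigma$. Its total complex is the compactly supported cohomology of that sheaf. By the claim, our sheaf of functors is constructible with respect to the faces of $\CV$. Computing its cohomology using these faces gives the second assertion.
\end{proof}

\section{Back to $\fg$-modules}\label{s:g}

In this section we deduce the theorems of the introduction for every central character, singular or not.

\ssec{Localization}\label{ss:loc}

\sssec{}

Choose $\lambda$ corresponding to $\chi$. By \cite[Sect.~2.5.1]{GY}, the functor $\Loc:\gmod^H_\chi\to\bC(H)$ is fully faithful, with right adjoint $\Gamma$. Both commute with forgetful functors and with $\Av_*$.

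The image of $\Loc$ is the left orthogonal of $\ker\Gamma$, so the functors $\Av_!$ preserve it as well. Hence $J_P$, $I^*_P$ and $I^!_P$ restrict to the functors with the same names on $\fg$-modules. The adjunctions of Theorem \ref{t:2nd} restrict to these full subcategories. This proves Theorem \ref{t:A}.

\sssec{}

Next we show that $\Psi_\tau$ and $\Psi_\tau^R$ preserve the image of $\Loc$. The projector $\Loc\circ\Gamma$ is compatible with the action of $G$. It is therefore right convolution with an object $\CQ$ of the Hecke category of $\lambda$-twisted sheaves on $B\backslash G/B$.

For every object $\CQ$ of that category there is a base change map $(j_*\CF)\star\CQ\to j_*(\CF\star\CQ)$. It is an isomorphism for invertible $\CQ$. The standard objects are invertible and generate the Hecke category under colimits and shifts. By continuity, the map is an isomorphism for all $\CQ$.

Thus $\Psi_\tau$ commutes with convolution. Using Lemma \ref{l:Psi}, the same argument applies to $\Psi_\tau^R$. So both functors, and hence $\DL$, restrict to $\fg$-modules.

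\sssec{}

By \cite[Lemma 2.6.5(b)]{GY}, the Serre functor of $\gmod^H_\chi$ is $\Gamma\circ\Se\circ\Loc$. For reductive $H$, Theorem \ref{t:DL} then gives
$$\Se_{\gmod^H_\chi}\circ\DL[r]\simeq\Gamma\circ\Se\circ\DL\circ\Loc[r]\simeq\Id.$$
By \cite[Theorem 2.6.2]{GY}, $\Se_{\gmod^H_\chi}$ is an equivalence with inverse $\PsId$. Hence $\PsId\simeq\DL[r]$ on $\gmod^H_\chi$. Together with Theorem \ref{t:DL}, this proves Theorem \ref{t:C}. Theorem \ref{t:B} now follows from Proposition \ref{p:symm}. \qed

\ssec{Other ground fields}\label{ss:field}

\begin{prop}
Let $(G,\theta)$ be defined over an algebraically closed field $k$ of characteristic $0$. Then the adjunctions of Theorem \ref{t:A} exist. Moreover, $\PsId$ has a finite filtration with subquotients
$$\bigoplus_{\on{cork}P=i}I^!_PJ_P[r-z-i].$$
\end{prop}

\begin{proof}
The arguments of Sect.~\ref{ss:loc} concerning averaging and Serre functors work over $k$. So it suffices to treat D-modules. The data, including $\lambda$, are defined over a countable algebraically closed subfield $k_0\subset k$. Embed $k_0$ into $\BC$. It is enough to prove the assertions over $k_0$.

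The averaging functors and $\PsId$ commute with extension of the ground field; for $\Av_!$ one uses Verdier duality. In particular, Lemma \ref{l:Ups} holds over $k_0$. In view of Proposition \ref{p:J} and \eqref{e:adjoints}, what remains is the existence of finitely many isomorphisms, and of one finite filtration, involving compositions of these functors.

Each such composition is continuous, so it is given by a kernel on a product of two stacks with finitely many points. It takes compact objects to coherent ones. Hence the kernel has finite-dimensional $!$-fibers and is coherent.

Maps out of a coherent object commute with filtered colimits that are uniformly bounded below. Our isomorphisms, their inverses and the successive extension classes exist over $\BC$. They are therefore defined over a finitely generated $k_0$-subalgebra of $\BC$. Specializing at a $k_0$-point of this algebra completes the proof.
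\end{proof}

\end{document}
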